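# The subsampled DFT is a restricted isometry with $s\log n\,(\log\log n)^2$ rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(s\log n(\log\log n)^2)$ random rows of the $n\times n$ discrete Fourier matrix have the restricted isometry property of order $s$. This confirms the conjectured bound $O(s\log n)$ up to the factor $(\log\log n)^2$. The best previous bound, $O(s\log s\log(n/s))$, is sharp for Walsh–Hadamard matrices, so the proof has to use the arithmetic of cyclic groups. It does so through a new container theorem for the large values of trigonometric polynomials.

## 1. Introduction

Write $e(\theta)=e^{2\pi i\theta}$, and identify $\mathbb Z_n$ with the set $I$ of integers in $(-n/2,n/2]$. For $x\in\mathbb C^I$, let $|x|_p$ be its $\ell_p$ norm and put
$$F_x(\omega)=\sum_{t\in I}x_te(t\omega)\quad(\omega\in\mathbb T=\mathbb R/\mathbb Z),\qquad f_x(u)=F_x(u/n)\quad(u\in\mathbb Z_n).$$
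Draw $u_1,\dots,u_m$ independently and uniformly from $\mathbb Z_n$, and define $A$ by $(Ax)_i=m^{-1/2}f_x(u_i)$. This matrix has the *restricted isometry property* (RIP) of order $s$ with constant $\delta$ if $\big||Ax|_2^2-1\big|\le\delta$ for all $s$-sparse unit vectors $x$.

Candès and Plan [CP] developed their RIPless theory because "it is unknown whether or not this property holds when the sample size $m$ is on the order of $s\log n$", a question "generally regarded as extremely difficult". Their theory recovers one fixed signal at a time, with a polylogarithmic loss in the error bound. It is widely conjectured that $O(s\log n)$ rows do give the RIP (see [RV, BLLMR]). For fixed $\delta$, the following numbers of rows were known to suffice.

| Authors | Rows |
|---|---|
| Candès–Tao [CT] | $s\log^6n$ |
| Rudelson–Vershynin [RV] | $s\log^2s\,\log(s\log n)\log n$ |
| Cheraghchi–Guruswami–Velingker [CGV] | $s\log^3s\,\log n$ |
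| Bourgain [B] | $s\log s\,\log^2n$ |
| Haviv–Regev [HR] | $s\log^2s\,\log n$ |
| Burstein–Iosevich–Krause [BIK] | $s\log(2s)\log(2en/s)$ |

All these bounds hold for every unitary matrix with entries of equal modulus. In that generality the last one is optimal. Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] showed that the Walsh–Hadamard matrix needs $\Omega(s\log s\log(n/s))$ random rows when $\min(s,n/s)\ge(\log_2 n)^{12}$. We show that the DFT needs far fewer. Let
$$\mathcal B_s=\{x:\ |x|_2\le1,\ |x|_1\le\sqrt s\},$$
a set that contains all $s$-sparse unit vectors.

**Theorem 1.** *For each $\delta\in(0,1)$ there is $C_\delta$ with the following property. Let $n\ge16$, $1\le s\le n$ and $0<\eta<1$. If*
$$m\ge C_\delta\,s\Big(\log n\,(\log\log n)^2+\log\frac1\eta\Big),$$
*then with probability at least $1-\eta$,*
$$\sup_{x\in\mathcal B_s}\big||Ax|_2^2-|x|_2^2\big|\le\delta .$$

For $s=n^\theta$ with $0<\theta<1$, this lowers the known bound from $s\log^2n$ to $s\log^{1+o(1)}n$. It improves on [BIK], and falls below the Walsh–Hadamard lower bound, whenever $\log\min(s,n/s)\gg(\log\log n)^2$.

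Every matrix with a small RIP constant has $\Omega(s\log(n/s))$ rows [FR, Chapter 10]. The random DFT needs $\Omega(s\log n)$ rows when $s$ is large and divides $n$ [BLM]. So Theorem 1 is optimal up to $(\log\log n)^2$ for, say, all $s\le n^{0.99}$. I do not remove this last factor, and I do not optimize $C_\delta$.

By [FR, Theorem 6.12], the RIP of order $2s$ with constant below $4/\sqrt{41}$ implies the following. For **all** $x$ and all $y$ with $|Ax-y|_2\le\nu$, every minimizer $\hat x$ of $|z|_1$ subject to $|Az-y|_2\le\nu$ satisfies
$$|\hat x-x|_2\le C\big(s^{-1/2}|x-x_s|_1+\nu\big),$$
where $x_s$ is a best $s$-sparse approximation of $x$. Thus a single random set of $O(s\log n(\log\log n)^2)$ frequencies stably recovers all nearly sparse signals from noisy data. Section 6 extends the result to continuous frequencies and to the multidimensional DFT.

The main new ingredient is the following.

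**Theorem 2 (containers).** *There is an absolute constant $C$ with the following property. Let $n\ge 16$, $k,M\ge1$ and $P\ge\log n$. Then there is a family of at most $n^{Ck\log P}$ subsets of $\mathbb Z_n$, each of size at most $MP^C$, such that whenever $|x|_1^2\le k$ and $n|x|_2^2\le M$, one of these sets contains all but at most $M/P$ points of $\{u:|f_x(u)|\ge1\}$.*

The standard sampling argument (Lemma 3 below) gives $n^{Ck\log(2+nP/M)}$ sets. When $P$ is polylogarithmic, Theorem 2 replaces a factor $\log n$ in the exponent by $\log\log n$.

**Outline.** Section 3 deduces Theorem 1 from Theorem 2. To prove Theorem 2, we restrict functions on $\mathbb T$ to cosets of a subgroup of random prime order.

- For large $k$ (Section 4), we first remove the additively structured part of the set. On the rest, the Fourier data of each coset can be described with $O(k\log P)$ bits, and $O(\log n)$ cosets suffice.
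- For small $k$ (Section 5), the large values on three cosets predict those on a fourth. A Fibonacci recursion then carries information from three initial cosets to uniformly random ones. Over $\mathbb F_2^r$ this recursion is periodic, and the argument fails there, as it must.

**Sources of ideas.** The use of one entropy potential across all scales is from [BIK]. Approximating level sets follows [B, HR]. Aliasing modulo primes and locating frequencies from phases are techniques of sparse Fourier algorithms [I, HIKP]. Lemma 7 is in the spirit of the container method of Kleitman and Winston [KW]. Shared randomness is removed by Newman's argument [N].

## 2. Conventions and tools

Put $L=\log n$. We assume that $n$ exceeds a sufficiently large constant, which may depend on $\delta$ in Theorem 1. For bounded $n$, Theorem 1 follows from Hoeffding's inequality for the entries of $A^*A$, and Theorem 2 holds with the single set $\mathbb Z_n$. Constants in $O(\cdot)$ and $\lesssim$ are absolute unless subscripted.

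For functions on $\mathbb T$ or $\mathbb Z_N$, the norms $\|\cdot\|_p$, inner products, convolutions and Fourier coefficients use the uniform probability measure $\mu$. For a finite set $S$ in an abelian group, let
$$r_S(u)=\#\{(u_1,u_2,u_3)\in S^3:u_1+u_2-u_3=u\},\qquad \operatorname{En}(S)=\sum_{u\in S}r_S(u).$$
For $S\subset\mathbb Z_N$, let $\phi_S(v)=\sum_{b\in S}e(bv/N)$. Then $\|\phi_S\|_2^2=|S|$ and $\|\phi_S\|_4^4=\operatorname{En}(S)$.

**Descriptions.** We count objects by encoding them. A *description* is a binary string from which a fixed deterministic decoder reconstructs the object. The decoder knows the parameters of the statement being proved, but not $x$, and has no computational limits. The *cost* of an object is the length of its shortest description, so at most $2^b$ objects have cost $b$. Lists of descriptions can be concatenated with a constant-factor overhead.

**Lemma 3 (Maurey sampling).** *Let $c\in\mathbb C^d$ with $|c|_1\le w$. There is a random vector $\xi$, called an atom, with $\mathbb E[2w\xi]=c$. It equals $0$ or $\zeta\mathbf e_t$, where $\zeta\in\{\pm1,\pm i\}$ and $t\in\operatorname{supp}c$. If $\tilde c$ is $2w$ times the average of $j$ independent atoms and $|v|_\infty\le1$, then*
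$$\mathbb P\Big(\Big|\sum_t(\tilde c_t-c_t)v_t\Big|>\lambda\Big)\le4e^{-j\lambda^2/(16w^2)}.$$

*Proof.* The positive and negative parts of the numbers $\operatorname{Re}c_t/2w$ and $\operatorname{Im}c_t/2w$ sum to at most $1$. Use them as probabilities, and apply Hoeffding's inequality to real and imaginary parts. ∎

The next lemma concerns a deterministic *learner*, which maintains an estimate $z$ of an unknown $x\in\mathbb C^d$. Suppose that $|v|_\infty\le1$ and $|\sum_t(x_t-z_t)v_t|\ge h>0$. Then we may send the learner a *correction of size $h$*. This is a triple $(v,h,\zeta)$, where $\zeta\in\{\pm1,\pm i\}$ satisfies $\operatorname{Re}\,\zeta\sum_t(x_t-z_t)v_t\ge h/2$.

**Lemma 4 (learner).** *Let $w>0$, and let $\mathcal K\subset\mathbb C^d$ be closed and convex with $0\in\mathcal K$. There is a learner, depending only on $d,w,\mathcal K$, whose estimates satisfy $z\in\mathcal K$ and $|z|_1\le2w$. For every $x\in\mathcal K$ with $|x|_1\le w$, the sizes of any sequence of corrections satisfy*
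$$\sum h^2\le32w^2\log\big(2+2d|x|_2^2/w^2\big).$$

*Proof.* For a probability vector $\nu$ on $[d]\times\{\pm1,\pm i\}$, put $z(\nu)_t=2w\sum_\zeta\zeta\,\nu(t,\zeta)$. Take the probabilities of the nonzero atoms for $x$ in Lemma 3, and spread the remaining mass uniformly. This gives $\nu^*$ with $z(\nu^*)=x$. By Jensen's inequality, its relative entropy satisfies
$$\mathrm{KL}(\nu^*\|\text{uniform})\le\log(4d|\nu^*|_2^2)\le\log(2+2d|x|_2^2/w^2).$$

The learner starts with the uniform $\nu$ and uses the estimate $z(\nu)$. Given a correction, it moves to the minimizer $\nu'$ of $\mathrm{KL}(\nu'\|\nu)$ over the closed convex set
$$\Big\{\nu':\ z(\nu')\in\mathcal K,\ \ \operatorname{Re}\,\zeta\sum_t(z(\nu')_t-z(\nu)_t)v_t\ge h/2\Big\}.$$
This set contains $\nu^*$. The Pythagorean inequality for relative entropy [Cs] and Pinsker's inequality give
$$\mathrm{KL}(\nu^*\|\nu)-\mathrm{KL}(\nu^*\|\nu')\ge \mathrm{KL}(\nu'\|\nu)\ge\tfrac12|\nu'-\nu|_1^2\ge\frac{h^2}{32w^2}.$$
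Sum over the corrections. ∎

**Lemma 5 (random primes).** *Let $B\ge2$, and let $N$ be a uniformly random prime in $[B,2B]$. For every integer $d\ne0$, we have $\mathbb P(N\mid d)\lesssim\log(2|d|)/B$.*

*Let $y$ be a linear combination of the indicators of the arcs $u/n+[-\sigma,\sigma]$, $u\in\mathbb Z_n$, where $n^{-2}\le\sigma\le1/(2n)$. Put*
$$\operatorname{al}_y(t)=\sum_{t'\ne t,\ t'\equiv t\ (N)}|\hat y(t')|^2 .$$
*Then*
$$\mathbb E\operatorname{al}_y(t)\lesssim\frac{L\|y\|_2^2}B\quad(t\in I),\qquad \mathbb E\sum_{t\in\mathbb Z}|\hat y(t)|^2\operatorname{al}_y(t)\lesssim\frac{L\|y\|_2^4}B.$$

*Proof.* There are $\gtrsim B/\log B$ primes in $[B,2B]$, and at most $\log|d|/\log B$ of them divide $d$.

Direct integration gives $|\hat y(t)|\le n^2\|y\|_2/|t|$. Using Parseval for $|t|\le n^5$ and this bound otherwise, we get $\sum_t|\hat y(t)|^2\log(2+|t|)\lesssim L\|y\|_2^2$. Both estimates now follow from $\log(2|t-t'|)\le\log(2+|t|)+\log(2+|t'|)$. ∎

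## 3. Theorem 2 implies Theorem 1

Put $h_j=2^{-j}\sqrt s$. In this section the decoder knows $n$, $s$ and a small number $\varepsilon=\varepsilon(\delta)$.

### 3.1. Approximation at low cost

**Proposition 6.** *Let $x\in\mathcal B_s$, and let $P\in[L,n]$ be an integer. There are functions $g$ and $G_0=0,G_1,G_2,\dots$ on $\mathbb Z_n$ such that*
$$\|g-G_j\|_\infty\le6h_j\ \ (j\ge0),\qquad\sum_j4^{-j}\operatorname{cost}(G_j)\lesssim L\log P,\qquad\|f_x-g\|_2^2\lesssim L/P.$$
*One can also take $g=f_x$, with $L^2$ in place of $L\log P$.*

*Proof.* **Step 1: covering coordinates.** We build a set $D\subset I$, initially empty, in stages $j=1,2,\dots$. Write $x'=x1_{I\setminus D}$. At stage $j$ we enlarge $D$ until
$$\mu\{|f_{x'}|>h_j\}\le\frac1{Ph_j^2}.\tag{1}$$

Suppose that $E=\{|f_{x'}|>h_j\}$ violates (1). In particular $Ph_j^2>1$. Define
$$\psi(t)=\frac1{|E|}\sum_{u\in E}\overline{\operatorname{sgn}f_{x'}(u)}\,e(tu/n).$$
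Then $\psi=f_c$ with $|c|_1=1$ and $n|c|_2^2=1/\mu(E)\le Ph_j^2$. Moreover $\sum_tx'_t\psi(t)>h_j$. So the function
$$\Theta(\rho)=s^{-1/2}\sum_{|\psi(t)|\ge\rho}|x'_t|$$
satisfies $\Theta\le1$ and $\int_0^1\Theta>2^{-j}$. Since $\int_1^\infty\frac{d\kappa}{\kappa\log^2(e\kappa)}=1$, there is $\rho=\kappa2^{-j-1}\le1$ with $\kappa\ge1$ and
$$\Theta(\rho)\ge\frac1{\kappa\log^2(e\kappa)}.$$
Note that $\kappa\le2^{j+1}\le2\sqrt{Ps}\le2n$.

Apply Theorem 2 to $c/\rho$, with $P^6$ in place of $P$ and with
$$k=\lceil\rho^{-2}\rceil\le8\cdot4^j/\kappa^2,\qquad M=\lceil Ph_j^2\rho^{-2}\rceil\le8Ps/\kappa^2.$$
Add the resulting container to $D$. By Cauchy–Schwarz, the points of $\{|\psi|\ge\rho\}$ that it misses carry $\ell_1$ mass of $x'$ at most
$$(M/P^6)^{1/2}\le\frac{3\sqrt s}{\kappa P^{5/2}}\le\tfrac12\sqrt s\,\Theta(\rho).$$
Hence $|x'|_1$ drops by $\theta\sqrt s$, where $\theta\ge\Theta(\rho)/2\gtrsim\kappa^{-2}$. The container therefore has size at most $\theta sP^{O(1)}$. Including its integer parameters, it has cost $O(kL\log P)=O(4^j\theta L\log P)$.

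Each stage terminates, because $D$ grows. Let $D_j$ be the set after stage $j$, and let $\theta_j$ be the sum of the values of $\theta$ in that stage. Then $\sum_j\theta_j\le1$. The final set $D=\bigcup D_j$ has size at most $sP^{O(1)}$.

**Step 2: learning on $D$.** List the elements of $D$ in order of entry, breaking ties by size. Run the learner for $x|_D$ in dimension $|D|$, with $w=\sqrt s$ and $\mathcal K$ the whole space. (If $D$ is empty, take $z=0$.) At stage $j$, send corrections of size $h_j$ with vectors $(1_{D_j}(t)e(tu/n))_{t\in D}$ until $G'_j:=f_{z1_{D_j}}$ satisfies
$$\|f_{x1_{D_j}}-G'_j\|_\infty\le h_j.\tag{2}$$
If stage $j$ uses $d_j$ corrections, Lemma 4 gives $\sum_j4^{-j}d_j\lesssim\log P$.

To replay the first $j$ stages, the decoder needs only the number $|D|$, the sets $D_1,\dots,D_j$, and the pairs $(u,\zeta)$ used so far. So $(G'_1,\dots,G'_j)$ has cost
$$\lesssim L+j+L\sum_{i\le j}(4^i\theta_i\log P+d_i).$$
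Multiplying by $4^{-j}$ and summing over $j$ gives $O(L\log P)$.

**Step 3: clipping.** Put $G_0=0$. Let $G_j(u)$ be the point nearest to $G'_j(u)$ in the closed disc of radius $6h_j$ about $G_{j-1}(u)$. Then $G_j$ is determined by $G'_1,\dots,G'_j$, and $g=\lim G_j$ satisfies $\|g-G_j\|_\infty\le6h_j$.

Suppose that $|f_x(u)-G'_i(u)|\le2h_i$ for $1\le i\le j$. As $|f_x|\le h_0$, no clipping occurs at $u$ up to stage $j$, and hence $|f_x(u)-g(u)|\le8h_j$. By (1) and (2),
$$\mu\{|f_x-g|>8h_j\}\le\sum_{i\le j}\frac1{Ph_i^2}\le\frac2{Ph_j^2}.$$
Also $|f_x-g|\le7h_0$. Therefore $\|f_x-g\|_2^2\lesssim\sum_{j\ge1}\min(h_j^2,1/P)\lesssim L/P$.

For the last assertion, run Step 2 with $D_j=I$ for all $j$, and put $G_j=G'_j$. ∎

### 3.2. Sampling

Let $\mu_m$ be the empirical measure of $u_1,\dots,u_m$, and let $\|\cdot\|_{(m)}$ be the norm of $L^2(\mu_m)$. Thus $|Ax|_2=\|f_x\|_{(m)}$. Put $P_l=\lceil L\rceil^{2^{l+2}}$, and let $J$ be the least index with $P_J>n$. Then $J\lesssim\log L$. Set $\beta=L+\log(1/\eta)$.

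For a fixed set $T$ and real $\lambda$, we have $\mathbb E\,e^{\lambda m\mu_m(T)}\le e^{m(e^\lambda-1)\mu(T)}$. So the inequality
$$\lambda\mu_m(T)\le(e^\lambda-1)\mu(T)+\frac{\operatorname{cost}(T)+\beta}m\tag{3}$$
fails with probability at most $e^{-\operatorname{cost}(T)-\beta}$. Take a union bound over all $T$ and over $\lambda\in\{\pm\varepsilon\}\cup\{\frac12\log P_l:0\le l<J\}$. The total failure probability is at most
$$(J+2)e^{-\beta}\sum_{b\ge0}(2/e)^b\le\eta.$$
From now on, assume that all these inequalities hold.

Call $g$ *$V$-simple* if there are $G_0=0,G_1,\dots$ with $\|g-G_j\|_\infty\le12h_j$ and $\sum_j4^{-j}\operatorname{cost}(G_j)\le V$. For such $g$, put $a_i=12\sqrt s(1-\varepsilon)^i$ for $i\ge0$. Let $j(i)$ be the least $j$ with $24h_j\le\varepsilon a_i$, and let $T_i=\{|G_{j(i)}|>(1-\varepsilon/2)a_i\}$. Then
$$\{|g|>a_i\}\subset T_i\subset\{|g|>a_{i+1}\}.$$
Since $|g|\le a_0$, the function $\Psi=\sum_i(a_i^2-a_{i+1}^2)1_{T_i}$ satisfies
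$$(1-\varepsilon)^2|g|^2\le\Psi\le(1-\varepsilon)^{-2}|g|^2.$$

We have $\operatorname{cost}(T_i)\lesssim\operatorname{cost}(G_{j(i)})+i+1$ and $a_i^2\lesssim_\varepsilon s4^{-j(i)}$. Each $j$ equals $j(i)$ for $O_\varepsilon(1)$ indices $i$. Summing (3) with weights $a_i^2-a_{i+1}^2$ therefore gives
$$\lambda\int\Psi\,d\mu_m\le(e^\lambda-1)\int\Psi\,d\mu+O_\varepsilon\big(s(V+\beta)/m\big).$$
The choices $\lambda=\pm\varepsilon$ and $\lambda=\frac12\log P_l$ yield, for every $V$-simple $g$,
$$\big|\|g\|_{(m)}^2-\|g\|_2^2\big|\le O(\varepsilon)\|g\|_2^2+O_\varepsilon\Big(\frac{s(V+\beta)}m\Big),\tag{4}$$
$$\|g\|_{(m)}^2\le O\big(P_l^{1/2}\big)\|g\|_2^2+O_\varepsilon\Big(\frac{s(V+\beta)}{m\log P_l}\Big).\tag{5}$$

Now let $x\in\mathcal B_s$. For $l<J$, let $g_l$ be given by Proposition 6 with $P=P_l$, and let $g_J=f_x$. The difference $g_{l+1}-g_l$ is $O(L\log P_l)$-simple. This includes $l=J-1$, because $L<2\log P_{J-1}$. Also $\|g_{l+1}-g_l\|_2^2\lesssim L/P_l$. The factor $\log P_l$ in the cost cancels in (5), so
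$$\|g_{l+1}-g_l\|_{(m)}^2\le O\big(LP_l^{-1/2}\big)+O_\varepsilon\Big(\frac{s(L+2^{-l}\beta)}m\Big).$$
By the triangle inequality,
$$\|f_x-g_0\|_{(m)}\le O(L^{-1/2})+O_\varepsilon\Big(J\sqrt{sL/m}+\sqrt{s\beta/m}\Big).$$
Moreover $\|g_0\|_2=|x|_2+O(L^{-3/2})$, and (4) applies to $g_0$ with $V=O(L\log L)$.

Choose $\varepsilon$ to be a small multiple of $\delta$, and then take $n$ and $C_\delta$ large. These three estimates give $\big|\|f_x\|_{(m)}^2-|x|_2^2\big|\le\delta$. This proves Theorem 1, assuming Theorem 2. ∎

## 4. Proof of Theorem 2 when $k\ge P^{400}$

We begin with reductions used in both this section and the next. If $M\ge n$ or $P\ge n$, the family $\{\mathbb Z_n\}$ works. Since $|x|_1^2\le n|x|_2^2$, we may replace $k$ by $\min(k,M)$. So, before dividing into cases, we assume $k\le M\le n$ and $P\le n$.

Put $S=\{|f_x|\ge1\}$. By Parseval, $|S|\le M$. It suffices to describe, with $O(kL\log P)$ bits, a set of size at most $MP^{O(1)}$ that misses at most $M/P$ points of $S$.

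Assume now that $k\ge P^{400}$, and put $\gamma=P^{-3}$ and $K=\gamma^{-60}=P^{180}$.

### 4.1. A localization lemma

**Lemma 7.** *Let $N\le MP^{O(1)}$. Let $X\subset\mathbb Z_N$ satisfy $|X|\le50M$ and $\operatorname{En}(X)\le50\gamma^{14}M^3$. Let $y:\mathbb Z_N\to\mathbb C$ satisfy $\|y\|_1\le10\sqrt k$ and $\|y\|_2^2\le10M$. Given $N$ and $X$, one can describe with $O(k)$ bits a set $W\subset\mathbb Z_N$ such that*
$$|W|\le kP^{O(1)},\qquad\sum_{b\in X}|\widehat{y1_{W^c}}(b)|^2\le\gamma M.$$

*Proof.* Convolution with $\phi=\phi_X$ is the orthogonal projection onto the frequencies in $X$. Put $\phi_0=\phi1_{\{|\phi|\le\gamma^4M\}}$. Then
$$\|\phi-\phi_0\|_1\le\frac{\|\phi\|_4^4}{(\gamma^4M)^3}\le50\gamma^2.$$

Start with $W=\emptyset$, and write $g=y1_{W^c}$. Suppose that $\langle\phi*g,g\rangle>\gamma M$. By Young's inequality,
$$|\langle\phi_0*g,g\rangle|\ge\gamma M/2,\qquad\|\phi_0*g\|_2^2\le40M.$$
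Put $\lambda=\gamma M/(40\sqrt k)$ and $T=\{|\phi_0*g|\ge\lambda\}$. The complement of $T$ contributes at most $\lambda\|g\|_1\le\gamma M/4$ to the inner product. By Cauchy–Schwarz,
$$\|g1_T\|_2^2\ge\gamma^2M/640.\tag{6}$$

Apply Lemma 3 to the vector $g/N$, with $w=10\sqrt k$ and $j=\lceil800\gamma^3k\rceil$ atoms. This gives a random function
$$Z(v)=\frac{20\sqrt k}j\sum_{i=1}^j\zeta_i\phi_0(v-v_i),\qquad\mathbb EZ=\phi_0*g,$$
where $\zeta_i=0$ for a zero atom. Its $j$ terms are independent and have modulus at most $\lambda$. Also
$$\mathbb E\|Z\|_2^2\le40M+\frac{400k}j\|\phi_0\|_2^2\lesssim\gamma^{-3}M.$$

Fix $v\in T$. Let $\bar z$ and $V$ be the mean and variance of $Z(v)$. Since $|\bar z|\ge\lambda$,
$$\mathbb E|Z(v)|^4\le8\big(|\bar z|^4+3V^2+4\lambda^2V\big)\le24\big(\mathbb E|Z(v)|^2\big)^2.$$
The Paley–Zygmund inequality gives $\mathbb P(|Z(v)|\ge\lambda/2)\ge1/50$. So, by (6) and Markov's inequality, the set $W'=\{|Z|\ge\lambda/2\}$ satisfies
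$$\mathbb E\|g1_{W'}\|_2^2\gtrsim\gamma^2M,\qquad\mathbb E\,\mu(W')\lesssim\gamma^{-5}k/M.$$
As $\|g1_{W'}\|_2^2\le10M$ always, it exceeds half its mean with probability $\gtrsim\gamma^2$. By Markov's inequality again, some outcome has both
$$\|g1_{W'}\|_2^2\gtrsim\gamma^2M,\qquad\mu(W')\lesssim\gamma^{-7}k/M.$$

Add this $W'$ to $W$ and repeat. The process stops after $O(\gamma^{-2})$ rounds, with $|W|\lesssim\gamma^{-9}kN/M$. Each $W'$ is described by its atoms, using $O(jL)$ bits. Since $\gamma^3k\ge1$, the total is $O(\gamma kL)=O(k)$. ∎

### 4.2. The container

**Step 1: the structured part.** The Fourier coefficients of $r_S$ on $\mathbb Z_n$ have $\ell_1$ norm $\|\phi_S\|_3^3\le M^2$. By Lemma 3 and a union bound, $O(K^2L)$ atoms give a function $\tilde r$ with $\|\tilde r-r_S\|_\infty\le M^2/(4K)$. Put
$$\Gamma_1=\{|\tilde r|\ge3M^2/(4K)\}.$$
Its cost is $O(K^2L^2)=O(k)$. Since $\sum_ur_S(u)\le M^3$, we have $|\Gamma_1|\le2KM$. On $R=S\setminus\Gamma_1$ we have $r_S<M^2/K$, so $\operatorname{En}(R)\le M^3/K$. From now on we regard $R\subset I$ as a set of integers. This cannot increase its energy.

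**Step 2: aliasing.** Let $Y:\mathbb T\to\mathbb C$ equal $nx_t$ on the arc of length $1/n$ centered at $-t/n$. Then
$$\|Y\|_1\le\sqrt k,\qquad\|Y\|_2^2\le M,\qquad\hat Y(u)=f_x(u)\frac{\sin(\pi u/n)}{\pi u/n}.$$
In particular $|\hat Y|\ge2/\pi$ on $R$. By Lemma 5 and Markov's inequality, there is a prime $N\in[KLM,2KLM]$ such that
$$\#\{(u_1,\dots,u_4)\in R^4:u_1+u_2\equiv u_3+u_4\ (N)\}\lesssim\frac{M^3}K,\qquad\sum_{u\in R}\operatorname{al}_Y(u)\lesssim\frac MK.\tag{7}$$
Describe $N$ with $O(L)$ bits. By (7), only $O(M/K)$ elements of $R$ share their residue modulo $N$ with another element of $R$. Discard them from $R$.

For $a\in\mathbb T$, define $y_a(v)=Y(a+v/N)$ on $\mathbb Z_N$. As a function of $a$, the coefficient $\hat y_a(b)$ has Fourier series $\sum_{u\equiv b\,(N)}\hat Y(u)e(ua)$. Hence
$$\int_{\mathbb T}|\hat y_a(u)-\hat Y(u)e(ua)|^2\,da=\operatorname{al}_Y(u).$$
Call $a$ *regular* if $\|y_a\|_1\le10\sqrt k$, $\|y_a\|_2^2\le10M$, and
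$$|\hat y_a(u)-\hat Y(u)e(ua)|\le0.01\tag{8}$$
for all but $C_1M/K$ elements $u\in R$. If $C_1$ is a large absolute constant, Markov's inequality shows that the regular $a$ have measure at least $0.7$.

**Step 3: the residues of $R$.** Take a regular $a$. By Lemma 3, some choice of $O(k\log(N/\gamma M))=O(k\log P)$ atoms gives a function $Z$ with $|Z-\hat y_a|\le0.01$ at all but $\gamma M$ points of $\mathbb Z_N$.

The set $X_0=\{|Z|\ge1/2\}$ has cost $O(kL\log P)$. By Parseval, $|X_0|\le50M$. By (8), it contains the residues of all but $O(\gamma M)$ elements of $R$. The decoder now computes
$$X=\{b\in X_0:r_{X_0}(b)\le\gamma^{14}M^2\},$$
which satisfies the hypotheses of Lemma 7. By Hölder's inequality and (7),
$$\sum_{b\in R\bmod N}r_{X_0}(b)\le\operatorname{En}(R\bmod N)^{1/4}\operatorname{En}(X_0)^{3/4}\lesssim\gamma^{15}M^3.$$
So $X$ still contains the residues of all but $O(\gamma M)$ elements of $R$.

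**Step 4: lifting the residues.** Let $q=\lceil C_2L\rceil$, with $C_2$ a large absolute constant. Fix $\tau_1,\dots,\tau_q\in\mathbb T$ such that, for every integer $0<|d|<n$,
$$|e(d\tau_i)-1|\ge1\quad\text{for at least half of the indices }i.\tag{9}$$
A random choice works, because each of these events has probability $2/3$. The decoder knows this sequence.

For each $i$, choose $a_i$ such that both $a_i$ and $a_i+\tau_i$ are regular. These points need not be described. For each of the $2q$ functions $y\in\{y_{a_i},y_{a_i+\tau_i}\}$, take the set $W$ of Lemma 7. Then sample $j=\lceil C_3k\rceil$ atoms from $y1_W/N$, independently for the different functions. For a large constant $C_3$, this estimates any given $\widehat{y1_W}(b)$ within $0.01$ with probability at least $0.99$. Call the two estimates for index $i$ $Z_i$ and $Z'_i$.

Each estimate depends only on the multiset of its atoms, and the number of such multisets is at most
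$$\binom{4|W|+j}j\le\big(e(1+4|W|/j)\big)^j=e^{O(k\log P)}.$$
So all the estimates together, including the sets $W$, cost $O(kL\log P)$.

All but $O(\gamma LM)$ elements $u\in R$ have their residue in $X$ and, for all $2q$ functions, satisfy both (8) and $|\widehat{y1_{W^c}}(u)|\le0.01$. Fix such a $u$. Independently for each $i$, with probability at least $0.98$,
$$|Z_i(u)-\hat Y(u)e(ua_i)|\le0.03,\qquad|Z'_i(u)-\hat Y(u)e(u(a_i+\tau_i))|\le0.03.$$
As $|\hat Y(u)|\ge2/\pi$, these two inequalities imply
$$|Z'_i(u)-Z_i(u)e(u\tau_i)|<\tfrac12|Z_i(u)|.\tag{10}$$
By Hoeffding's inequality and a union bound, there is an outcome in which every such $u$ satisfies (10) for at least $0.9q$ indices. Fix it, and let
$$\Gamma_2=\{u\in I:\ u\bmod N\in X\text{ and (10) holds for at least }0.9q\text{ indices}\}.$$

Suppose that $u,u'\in\Gamma_2$ are congruent modulo $N$. The functions $Z_i,Z'_i$ take the same values at $u$ and $u'$, so $|e(u\tau_i)-e(u'\tau_i)|<1$ for at least $0.8q$ indices. By (9), $u=u'$. Hence $|\Gamma_2|\le|X|\le50M$.

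The set $\Gamma_1\cup\Gamma_2$ has the required size and cost. It misses $O(\gamma LM)\le M/P$ points of $S$. ∎

## 5. Proof of Theorem 2 when $k<P^{400}$

Put $Q=\max(k,P)$ and $\alpha=M/n$. Then $L\le Q\le n$, $\log Q\lesssim\log P$ and $|x|_2^2\le\alpha$.

The learner can be taught $S$ with $O(kL)$ corrections, but naming an arbitrary correction takes about $L$ bits. We will find corrections that can be named with $O(\log Q)$ bits.

**Step 1: an additively rich core.** Starting from $S$, repeatedly delete a point that has fewer than $Q^{-10}M^2$ representations $u_1+u_2-u_3$ by elements of the current set. Let $E$ be what remains, and let $R=S\setminus E$. Charging each additive quadruple in $R$ to its first deleted entry gives $\operatorname{En}(R)\le4Q^{-10}M^3$.

Put $\psi(t)=\sum_{u\in R}\overline{\operatorname{sgn}f_x(u)}\,e(tu/n)$. By Hölder's inequality,
$$|R|^4\le\Big|\sum_tx_t\psi(t)\Big|^4\le|x|_1^2\,|x|_2^2\sum_t|\psi(t)|^4\le kM\operatorname{En}(R)\le4Q^{-9}M^4.$$
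So $|R|\le M/Q^2$. It remains to cover all but $M/Q^2$ points of $E$.

Let $\sigma=1/(nQ)$. For $U\subset\mathbb Z_n$, write $U^+=\bigcup_{u\in U}(u/n+[-\sigma,\sigma])\subset\mathbb T$. If $|z|_1\le2\sqrt k$, then $|F_z'|\le2\pi n\sqrt k$, so
$$|F_z(\omega)-F_z(\omega')|\le1/4\quad\text{when }|\omega-\omega'|\le2\sigma.\tag{11}$$

Put $y=1_{E^+}$ and $r=y*y*y(-\,\cdot)$. Then $\|y\|_2^2\le\alpha$. The triple convolution of $1_{[-\sigma,\sigma]}$ is at least $\sigma^2$ on $[-\sigma,\sigma]$. Hence
$$r\ge Q^{-10}M^2\sigma^2=Q^{-12}\alpha^2\quad\text{on }E^+.\tag{12}$$

**Step 2: windows.** For a prime $N$, define a norm on $\mathbb C^I$ by
$$[z]_N^2=\sum_{b\in\mathbb Z_N}\Big(\sum_{t\equiv b\,(N)}|z_t|\Big)^2.$$
Let $B=Q^{50}/\alpha$. For a random prime in $[B,2B]$, Lemma 5 gives $\mathbb E[x]_N^2\le\alpha+O(kL/B)\le2\alpha$. By Markov's inequality and Lemma 5, we can fix a prime $N\in[B,2B]$ with
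$$[x]_N^2\le6\alpha,\qquad\sum_t|\hat y(t)|^2\operatorname{al}_y(t)\lesssim LQ^{-50}\alpha^3.\tag{13}$$
Describe it with $O(L)$ bits.

Let $H=\{v/N:v\in\mathbb Z_N\}\subset\mathbb T$, and call its cosets *windows*. Put $\mathcal K=\{z:[z]_N^2\le6\alpha\}$. By Parseval on $\mathbb Z_N$, the mean of $|F_z|^2$ on any window is at most $[z]_N^2$. So for $z\in\mathcal K$,
$$\text{every window has at most }96\alpha N\le192Q^{50}\text{ points where }|F_z|\ge1/4.\tag{14}$$

The *main learner* is that of Lemma 4, in dimension $n$, with $w=\sqrt k$ and this $\mathcal K$. It will receive corrections of size $1/2$ with vectors $(e(tu/n))_t$. There can be at most $d_0=O(kL)$ of these. Its possible estimates therefore lie in a set $\mathcal Z$ that is independent of $x$, given $N$, and satisfies
$$|\mathcal Z|\le(4n+1)^{d_0}\le e^{O(Q^3)}.$$
For $z\in\mathcal Z$, put $\Gamma(z)=\{|f_z|\ge1/2\}$. Since $|z|_2^2\le6\alpha$, we have $|\Gamma(z)|\le24M$. By (11) and (14), each of $E^+$ and $\Gamma(z)^+$ has at most $96\alpha N$ points in every window.

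Say that a set *covers* a window $W$ if it contains all but at most $Q^{-13}\alpha N$ points of $E^+\cap W$.

**Step 3: three windows predict a fourth.** Call $(a_1,a_2,a_3)\in\mathbb T^3$ *good* if it has the following property: whenever $U_i$ covers $a_i+H$ for $i=1,2,3$, the set $U_1+U_2-U_3$ covers $a_1+a_2-a_3+H$.

*Claim. A uniformly random triple is good with probability $1-O(Q^{-12})$.*

To prove this, define
$$\rho(a_1,a_2,a_3)=N^{-2}\sum_{h,h'\in H}y(a_1+h)\,y(a_2+h')\,y(a_3+h+h').$$
Its Fourier series on $\mathbb T^3$ is
$$\sum_{t_1\equiv t_2\equiv t_3\ (N)}\hat y(t_1)\hat y(t_2)\overline{\hat y(t_3)}\,e(t_1a_1+t_2a_2-t_3a_3).$$
The terms with $t_1=t_2=t_3$ sum to $r(a_1+a_2-a_3)$. In every other term, $t_1\ne t_2$ or $t_1\ne t_3$. For each residue $b$,
$$\sum_{t\equiv b}|\hat y(t)|^2=\int_{\mathbb T}\Big|\frac1N\sum_{h\in H}y(a+h)e(-bh)\Big|^2da\le(96\alpha)^2.$$
So Parseval and (13) give
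$$\mathbb E\,|\rho(a_1,a_2,a_3)-r(a_1+a_2-a_3)|^2\lesssim LQ^{-50}\alpha^5.\tag{15}$$

For $h\in H$, the point $\omega=a_1+a_2-a_3+h$ has exactly $N^2\rho(a_1+h,a_2,a_3)$ representations $\omega_1+\omega_2-\omega_3$ with $\omega_i\in E^+\cap(a_i+H)$. Call $\omega$ *poor* if it lies in $E^+$ and has fewer than $\frac12Q^{-12}\alpha^2N^2$ such representations. By (12), (15) and Chebyshev's inequality, the expected number of poor points is $O(LQ^{-26}\alpha N)$. So with probability $1-O(Q^{-12})$ there are at most $Q^{-13}\alpha N$ of them.

Suppose that this holds and that $U_i$ covers $a_i+H$ for each $i$. In a representation of a given $\omega$, any two of the $\omega_i$ determine the third. So the number of representations with some $\omega_i\notin U_i$ is at most
$$3\cdot Q^{-13}\alpha N\cdot96\alpha N<\tfrac12Q^{-12}\alpha^2N^2.$$
Hence every point of $E^+$ in the fourth window that is not poor lies in $U_1+U_2-U_3$. This proves the claim.

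**Step 4: Fibonacci paths.** Let $\varphi_0=0,\varphi_1=1,\varphi_2,\dots$ be the Fibonacci numbers. Let $q=O(L)$ be the least index with $\varphi_q\ge1/\sigma$, and let $T=\lceil Q^7\rceil$. Choose $a,b_0,b_1$ uniformly in $\mathbb T$ and $\xi_1,\dots,\xi_T$ uniformly in $[0,1/\varphi_q]$, all independently. For $1\le l\le T$, define
$$c_{l,0}=b_0,\qquad c_{l,1}=b_1+\xi_l,\qquad c_{l,i}=c_{l,i-1}+c_{l,i-2}\quad(2\le i\le q).$$
Put $W_{l,i}=a+c_{l,i}+H$. We show that with probability at least $1/2$, both of the following hold.

- **(G1)** Every triple $(a+c_{l,i-1},\,a+c_{l,i-2},\,a)$ with $2\le i\le q$ is good.
- **(G2)** If $z\in\mathcal Z$ and $\Gamma(z)^+$ covers all of $W_{1,q},\dots,W_{T,q}$, then $|E\setminus\Gamma(z)|\le M/Q^2$.

The Fibonacci map preserves the uniform measure on $\mathbb T^2$. So each triple in (G1) is uniform on $\mathbb T^3$, and (G1) fails with probability $O(TqQ^{-12})=O(Q^{-4})$.

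For (G2), note that $c_{l,q}=\varphi_{q-1}b_0+\varphi_qb_1+\varphi_q\xi_l$. Given $a,b_0,b_1$, the windows $W_{l,q}$ are therefore independent and uniform. Fix $z$ with $|E\setminus\Gamma(z)|>M/Q^2$. The density of $E^+\setminus\Gamma(z)^+$ in a uniform window has mean at least $2\alpha Q^{-3}$ and never exceeds $96\alpha$. So $\Gamma(z)^+$ fails to cover a uniform window with probability at least $Q^{-3}/96$. Hence (G2) fails with probability at most
$$|\mathcal Z|\,e^{-TQ^{-3}/96}\le e^{O(Q^3)-Q^4/96}<1/4.$$

Given $N$, conditions (G1) and (G2) depend on $x$ only through $E$, which has at most $2^n$ possible values. By a union bound over $n+1$ independent trials, there is a fixed list of $n+1$ outcomes $(a,b_0,b_1,\xi_1,\dots,\xi_T)$ that contains a successful one for every $E$ arising with this $N$. The decoder knows this list. We name a successful outcome with $O(L)$ bits.

**Step 5: the three initial windows.** Let $a'\in\{a,\,a+b_0,\,a+b_1\}$. Then
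$$F_x(a'+v/N)=\sum_{b\in\mathbb Z_N}x'_be(bv/N),\qquad x'_b=\sum_{t\equiv b}x_te(ta').$$
Here $|x'|_1\le\sqrt k$ and $|x'|_2^2\le6\alpha$. A separate, unconstrained learner in dimension $N$ approximates $F_x$ within $1/8$ on this whole window after
$$O\big(k\log(2+12N\alpha)\big)=O(k\log Q)$$
corrections. Each takes $O(L)$ bits, so the total is $O(kL\log Q)$.

Let $U(a')$ be the set of points of $a'+H$ where the approximation has modulus at least $3/8$. It contains all points of the window where $|F_x|\ge1/2$, and by (14) it has at most $192Q^{50}$ points. By (11), $|F_x|\ge1/2$ within distance $\sigma$ of $E^+$, and we have $\xi_l\le\sigma$. So the sets
$$U_*=U(a),\qquad U_{l,0}=U(a+b_0),\qquad U_{l,1}=U(a+b_1)+\xi_l$$
cover $a+H$, $W_{l,0}$ and $W_{l,1}$ respectively.

**Step 6: cheap corrections.** Run the main learner. When its estimate is $z$, put $U_{l,i}=\Gamma(z)^+\cap W_{l,i}$ for $2\le i\le q$. The decoder knows $U_*$ and all the $U_{l,i}$, and each of these sets has at most $192Q^{50}$ points.

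Suppose that some $U_{l,i}$ does not cover $W_{l,i}$. For that $l$, take the least such $i$; then $i\ge2$. By (G1), the set $U_{l,i-1}+U_{l,i-2}-U_*$ does cover $W_{l,i}$. It therefore contains a point $\omega\in E^+\setminus\Gamma(z)^+$.

Let $u/n$ be the grid point nearest to $\omega$. Then $u\in E\setminus\Gamma(z)$, so $|f_x(u)-f_z(u)|\ge1/2$, and $u$ supplies a correction. To name it, we give $l$, $i$, $\zeta$, and one element from each of the three sets. This takes $O(\log Q)$ bits.

After at most $d_0=O(kL)$ corrections, every $U_{l,i}$ covers its window. By (G2), the final set $\Gamma(z)$ then misses at most $M/Q^2$ points of $E$. So it misses at most $2M/Q^2\le M/P$ points of $S$. It has size at most $24M$ and cost $O(kL\log Q)=O(kL\log P)$.

This completes the proof of Theorem 2, and hence of Theorem 1. ∎

## 6. Continuous frequencies and higher dimensions

**Corollary 8.** *Fix $d\ge1$ and $\delta\in(0,1)$. Let $x$ be indexed by a box $\prod_{j\le d}\{0,\dots,n_j-1\}$ with $n\ge16$ points, let $1\le s\le n$, and put $F_x(\omega)=\sum_tx_te(t\cdot\omega)$. Let $\omega_1,\dots,\omega_m$ be independent and uniform, either on $\mathbb T^d$ or on the DFT grid $\prod_jn_j^{-1}\mathbb Z/\mathbb Z$. If $m\ge C_{\delta,d}\,s\log n(\log\log n)^2$, then*
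$$\Delta:=\mathbb E\sup_{x\in\mathcal B_s}\Big|\frac1m\sum_i|F_x(\omega_i)|^2-|x|_2^2\Big|\le\delta.$$

*Proof.* As before, we may assume that $n$ is large. Choose distinct primes $p_1,\dots,p_d\in[n^3,2^dn^3]$. The grid $\prod_jp_j^{-1}\mathbb Z/\mathbb Z$ is cyclic of order $n^{O(d)}$, and the points of the box give distinct characters of it. Apply Theorem 1 to this grid, with a small constant $\delta'$ and $\eta=n^{-2}$. The supremum never exceeds $s$, so its expectation is at most $\delta'+1/n$. Rounding a point of $\mathbb T^d$ to this grid changes $|F_x|^2$ by $O(d/n)$. This proves the continuous case.

For the DFT grid, let $\mathcal R=\mathbb E\sup_{x\in\mathcal B_s}|m^{-1}\sum_i\epsilon_i|F_x(\omega_i)|^2|$, with independent random signs $\epsilon_i$. In either model, the symmetrization inequalities give $\Delta\le2\mathcal R$ and $\mathcal R\le2\Delta+m^{-1/2}$.

Round a uniform $\omega\in\mathbb T^d$ to the nearest point $\omega'$ of the DFT grid, and put $\theta_j=n_j(\omega'_j-\omega_j)\in[-\frac12,\frac12]$. In multi-index notation,
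$$F_x(\omega')=\sum_{p}\frac{(2\pi\theta)^p}{p!}F_{x^{(p)}}(\omega),\qquad x^{(p)}_t=i^{|p|}x_t\prod_j(t_j/n_j)^{p_j},$$
and $x^{(p)}\in\mathcal B_s$. Expand $|F_x(\omega')|^2$ using
$$\operatorname{Re}(F_v\overline{F_w})=|F_{(v+w)/2}|^2-|F_{(v-w)/2}|^2 .$$
Conditionally on the sample, apply the contraction principle to the real multipliers $(2\pi\theta)^{p+p'}$, which are bounded by $\pi^{|p|+|p'|}$. This gives $\mathcal R_{\rm grid}\le2e^{2\pi d}\,\mathcal R_{\mathbb T^d}$. The continuous case, with a smaller $\delta$, finishes the proof. ∎
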